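# Optimal loss in Strichartz estimates for bounded magnetic fields via decoupling and magnetic waveguides

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the loss of derivatives in the local in time Strichartz inequality for magnetic Laplacians on $\mathbb R^d$ ($d\ge2$) when the field is bounded and no decay is assumed. For fields of class $C^r$, $0\le r\le1$, and admissible pairs with $p\ge q$, the optimal loss is $\big(\frac{d-1}{3+r}+\frac15\big)\big(\frac12-\frac1q\big)$. The value for $r=1$ is also optimal among smooth fields with all derivatives bounded.

## 1. Introduction

### 1.1. Main goals

Let $H=\frac12(-i\nabla-A)^2$ on $\mathbb R^d$, with a bounded magnetic field $B=dA$. We ask for which $s$ one has
$$\|e^{-itH}f\|_{L^p([0,1];L^q)}\le C\|(1+H)^{s/2}f\|_{L^2}.\tag{1.1}$$
Here $(p,q)$ is *admissible*: $p\ge2$, $2\le q<\infty$ and $2/p=d\gamma$, where $\gamma:=\frac12-\frac1q$.

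Yajima's dispersive estimate [Y] gives $s=0$ when the derivatives of $A$ are bounded and those of $B$ are $O(|x|^{-1-\epsilon})$. Mizutani [M] allows faster growth, with a loss in weighted spaces, if $A$ satisfies symbol estimates. These hypotheses exclude, for instance, every non-constant periodic field. For global in time estimates with decaying potentials see [EGS, DFVV], and for global in time counterexamples see [FG]. To our knowledge, the optimal $s$ for general bounded fields, smooth or not, was unknown for every pair with $q>2$.

Theorem 5.1 determines it when $p\ge q$. This range includes Strichartz's original exponent $p=q=2(d+2)/d$. For fields of class $C^r$ the threshold is $\kappa\gamma$, where
$$\kappa:=\frac{d-1}{3+r}+\frac15.\tag{1.2}$$
Cutting time into frequency dependent intervals, as in [BGT, T], suggests the value $d/(3+r)$. A single narrow waveguide, in the spirit of [ST], only gives $(d-1)/(3+r)$. The answer lies strictly between them. Dispersion along the direction of motion is hard to suppress, because a magnetic field conserves speed. At frequency $\lambda$ it can nevertheless be cancelled over a band of width almost $\lambda^{1/5}$.

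The upper bound combines a refined Strichartz inequality (Proposition 2.3) with a bound on the mass in small balls (Proposition 3.2). The lower bound comes from a translation invariant field of the type studied by Iwatsuka [I], with an almost affine band (Proposition 4.4). It holds for all admissible pairs. We do not settle the upper bound for $p<q$, nor the borderline case $s=\kappa\gamma$.

### 1.2. General notation

We write $D=-i\nabla$ and $\|\cdot\|$ for the $L^2$ norm. Throughout, $\lambda$ is a large parameter and
$$\nu:=\lambda^{1/(3+r)},\qquad p_0:=2+4/d.$$
The constants implied by $\lesssim$ and $\sim$ are independent of $\lambda$. Auxiliary notation is local to each section.

### 1.3. The magnetic field

Let $A\in L^2_{\rm loc}(\mathbb R^d;\mathbb R^d)$ and $B_{jk}=\partial_jA_k-\partial_kA_j$. We fix $r\in[0,1]$ and assume
$$|B|_r:=\|B\|_\infty+\sup_{0<|h|\le1}|h|^{-r}\|B(\cdot+h)-B\|_\infty<\infty.$$
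Thus $r=0$ means bounded and $r=1$ means bounded and Lipschitz. Put $\Pi=D-A$, define $H=\frac12\Pi^2$ by its quadratic form, and let $P=\sqrt{2H}$.

A *solution of frequency* $\lambda$ is a function $u(t)=e^{-itH}f$ with $f=1_{[\lambda,2\lambda]}(P)f$ and $\|f\|=1$. Its local mass is
$$\mathsf M(t):=\sup_x\int_{|y-x|\le1/\nu}|u(t,y)|^2\,dy.$$
Gauge transformations by real functions in $H^1_{\rm loc}$ intertwine the corresponding operators [L] and leave $|u|$ unchanged.

**Lemma 1.1.** *Let $\Lambda\ge1$. After a gauge transformation, $A=A_\Lambda+a$, where $A_\Lambda$ is smooth and $\|a\|_\infty\lesssim\Lambda^{-1-r}$. The field of $A_\Lambda$ satisfies $|B_\Lambda|\lesssim1$ and $|\partial^\alpha B_\Lambda|\lesssim\Lambda^{|\alpha|-r}$ for $|\alpha|\ge1$. The associated operator $H_\Lambda$ has the same domain as $H$, and*
$$\|(H-H_\Lambda)v\|\lesssim\Lambda^{-1-r}(\|Pv\|+\|v\|).$$

*Proof.* Let $\phi_\Lambda$ be a radial mollifier at scale $1/\Lambda$ and $A_\Lambda=A*\phi_\Lambda$. By Newton's theorem, $\Delta\Gamma=\delta_0-\phi_\Lambda$ has a radial solution supported in $|x|\le1/\Lambda$. Set
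$$a_k:=\sum_j\partial_j\Gamma*B_{jk}=A_k-(A_\Lambda)_k-\partial_k\sum_j\partial_j\Gamma*A_j.$$
The last term is a gauge term. Since $\nabla\Gamma$ is odd and $O(|x|^{1-d})$, we get $|a|\lesssim\Lambda^{-1-r}$. Since $B$ is antisymmetric, $\operatorname{div}a=0$. Hence $H=H_\Lambda-a\cdot(D-A_\Lambda)+\frac12|a|^2$, and the claims follow. ∎

## 2. The phase space frame

### 2.1. Definition

In this section we use Lemma 1.1 with $\Lambda=\nu$. For $x\in\mathbb R^d$ let
$$(U_xv)(y):=e^{-i\int_{[x,x+y]}A_\nu}\,v(x+y).$$
Differentiating the phase gives
$$U_x(D-A_\nu)=(D_y+b)U_x,\qquad D_xU_x=\big(D_y+b+A_\nu(x)-B_\nu(x)y-c\big)U_x,\tag{2.1}$$
where
$$b=\int_0^1sB_\nu(x+sy)y\,ds,\qquad c=\int_0^1\big(B_\nu(x+sy)-B_\nu(x)\big)y\,ds.$$

Fix a real $g\in C_0^\infty(|y|<1)$ with $\|g\|=1$, and let $g_\nu(y)=g(\nu y)$. For $\delta\ge\nu$ let $\chi_\delta$ be the indicator of $[0,\delta)^d$, and define
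$$\mathcal G^\delta_{x,\xi}v:=\chi_\delta(D)\big[e^{-i\xi\cdot y}g_\nu U_xv\big],\qquad d\mathfrak m_\delta:=(\nu/\delta)^d\,dx\,d\xi.$$
Plancherel's theorem gives $\int\|\mathcal G^\delta_{x,\xi}v\|^2d\mathfrak m_\delta=\|v\|^2$. This is a continuous, two-scale variant of the tight magnetic Gabor frame of Cornean, Helffer and Purice [CHP], from which we take the local gauge factors. Magnetic wave packets are used for the evolution problem in [FW].

More generally, if $m(x,y)$ is supported in $|y|\le1/\nu$, then
$$\int\big\|\chi_\delta(D)[e^{-i\xi\cdot y}m\,U_xv]\big\|^2d\mathfrak m_\delta\lesssim\|m\|_\infty^2\|v\|^2.\tag{2.2}$$

### 2.2. Evolution of the frame coefficients

Let $\Phi_s$ be the flow of $\dot x=\xi$, $\dot\xi=B_\nu(x)\xi$. It preserves $\mathfrak m_\delta$.

**Lemma 2.1.** *Let $u$ be a solution of frequency $\lambda$ and $t\in\mathbb R$. There is a real phase $\theta=\theta(s,x,\xi)$ such that $v(s):=e^{i\theta}\mathcal G^\delta_{\Phi_s(x,\xi)}u(t+s)$ satisfies*
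$$\int\big\|v(s)-e^{-isD^2/2}v(0)\big\|^2d\mathfrak m_\delta\lesssim s^2\nu^2\delta^2.$$

*Proof.* Write $(x,\xi)$ for the moving point and take $\dot\theta=-\xi\cdot A_\nu(x)-\frac12|\xi|^2$. By (2.1), the function $\tilde v=e^{i\theta-i\xi\cdot y}U_xu$ solves
$$i\partial_s\tilde v=\big(\tfrac12(D+b)^2+\xi\cdot c\big)\tilde v+e^{i\theta-i\xi\cdot y}U_x(H-H_\nu)u.$$
The terms $\dot\xi\cdot y$ and $\xi\cdot B_\nu(x)y$ have cancelled by antisymmetry.

By Duhamel's formula and the invariance of $\mathfrak m_\delta$, it suffices to bound $(i\partial_s-\frac12D^2)v$ by $C\nu\delta$ in $L^2(d\mathfrak m_\delta;L^2)$. There are three contributions.

First, $\|(H-H_\nu)u\|\lesssim\lambda\nu^{-1-r}=\nu^2$.

Second, $g_\nu(D+b)^2-D^2g_\nu=D\cdot m_1+m_0$, with $|m_1|\lesssim\nu$ and $|m_0|\lesssim\nu^2$. Since $\|\chi_\delta(D)D\|\lesssim\delta$, estimate (2.2) applies.

Third, for $G=g_\nu c\,U_xu$ Plancherel's theorem gives
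$$\delta^{-d}\int|\xi|^2\|\chi_\delta(D)e^{-i\xi\cdot y}G\|^2d\xi\lesssim\delta^2\|G\|^2+\|DG\|^2.$$
We have $|g_\nu c|\lesssim\nu^{-1-r}$ and $|\nabla_y(g_\nu c)|\lesssim\nu^{-r}$. After integration in $x$, (2.1) bounds this contribution by $C\nu^{-1-r}(\delta+\lambda)\lesssim\nu\delta$. ∎

### 2.3. A refined Strichartz inequality

We use the decoupling theorem of Bourgain and Demeter [BD]. Suppose that $F$ on $\mathbb R^{1+d}$ has Fourier support in $\{(\tau,\eta):\eta\in[0,1)^d,\ |\tau+|\eta|^2/2|\le K^{-2}\}$, with $K\in\mathbb N$. Then
$$\|F\|_{p_0}\le C_\epsilon K^\epsilon\Big(\sum_Q\|F_Q\|_{p_0}^2\Big)^{1/2},$$
where $Q$ runs over the partition of $[0,1)^d$ into cubes of side $1/K$, and $F_Q=1_Q(D)F$.

Define $\Psi(h):=\|h\|_{p_0}^{p_0}\|h\|^{2-p_0}$, with $\Psi(0)=0$. Fix a Schwartz function $\omega$ with $\operatorname{supp}\hat\omega\subset[-1,1]$ and $\int|\omega|^{p_0}=1$, and put $\omega_\tau(s)=\tau^{-1}|\omega(s/\tau)|^{p_0}$.

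**Lemma 2.2.** *Let $h,h'$ have Fourier support in a cube of side $\delta$. Then*
$$\Psi(h)\lesssim\delta^2\|h\|^2,\qquad\Psi(h)\lesssim\Psi(h')+\delta^2\|h-h'\|^2.\tag{2.3}$$
*If the cube is divided into cubes $Q$ of side $\delta/K$, and $\tau=K^2\delta^{-2}$, then*
$$\int\omega_\tau\Psi(e^{-isD^2/2}h)\,ds\le C_\epsilon K^\epsilon\sum_Q\int\omega_\tau\Psi(e^{-isD^2/2}h_Q)\,ds.\tag{2.4}$$

*Proof.* The first bound is Bernstein's inequality. It implies the second if $\|h-h'\|\ge\frac12\|h\|$. Otherwise $\|h'\|\le\frac32\|h\|$, and we divide
$$\|h\|_{p_0}^{p_0}\lesssim\|h'\|_{p_0}^{p_0}+\delta^2\|h-h'\|^{p_0}$$
by $\|h\|^{p_0-2}$.

For (2.4), apply the rescaled decoupling theorem to $F=\omega(s/\tau)e^{-isD^2/2}h$. Hölder's inequality and $\sum\|h_Q\|^2=\|h\|^2$ then give
$$\Big(\sum_Q\|F_Q\|_{p_0}^2\Big)^{p_0/2}\le\|h\|^{p_0-2}\sum_Q\|F_Q\|_{p_0}^{p_0}\|h_Q\|^{2-p_0}.\qquad∎$$

The next result is a magnetic relative of the refined decoupling inequality of [GIOW]; see [CLPY] for weighted formulations. Decoupling in small steps to handle variable coefficients goes as in [BHS].

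**Proposition 2.3.** *For a solution of frequency $\lambda$, an interval $I$ of length $\nu^{-2}$ and $\epsilon>0$,*
$$\int_I\|u(t)\|_{p_0}^{p_0}dt\lesssim_\epsilon\lambda^\epsilon\big(\sup_I\mathsf M\big)^{2/d}+|I|.$$

*Proof.* Let
$$S_\delta(t)=\int\Psi(\mathcal G^\delta_{x,\xi}u(t))\,d\mathfrak m_\delta,\qquad\Sigma_\delta=\sup_{|I|=\nu^{-2}}\int_IS_\delta.$$
By (2.3), $\Sigma_\nu\lesssim1$.

Let $\delta\ge K\nu$ and let $v$ be as in Lemma 2.1. For $Q=\eta+[0,\delta/K)^d$, the function $v_Q(s)$ equals $\mathcal G^{\delta/K}_{x(s),\xi(s)+\eta}u(t+s)$ up to a unimodular factor. Therefore
$$\int\Psi(v(s))\,d\mathfrak m_\delta=S_\delta(t+s),\qquad\sum_Q\int\Psi(v_Q(s))\,d\mathfrak m_\delta=S_{\delta/K}(t+s).$$
Use (2.3) to replace $v$ by its free evolution, apply (2.4), and use (2.3) again on each $Q$. By orthogonality and Lemma 2.1, both replacements cost $O(\delta^2\cdot\tau^2\nu^2\delta^2)=O(K^4\nu^2)$. Thus
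$$\int\omega_\tau(s)S_\delta(t+s)\,ds\le C_\epsilon K^\epsilon\Big(\int\omega_\tau(s)S_{\delta/K}(t+s)\,ds+K^4\nu^2\Big).$$
Since $\tau\le\nu^{-2}$, integration in $t$ gives $\Sigma_\delta\le C_\epsilon K^\epsilon(\Sigma_{\delta/K}+K^4)$. Take $K=\lceil\lambda^\epsilon\rceil$ and iterate $\lceil(d+2)/(2\epsilon)\rceil$ times. We obtain a scale $\delta\ge\lambda^{(d+2)/2}$ with $\Sigma_\delta\lesssim_\epsilon\lambda^{C_d\epsilon}$.

Now put $h_x=g_\nu U_xu(t)$. Then $\|u(t)\|_{p_0}^{p_0}\sim\nu^d\int\|h_x\|_{p_0}^{p_0}dx$ and $\|h_x\|^2\lesssim\mathsf M(t)$. The function
$$h_x^0:=\delta^{-d}\int_{[-2\delta,2\delta]^d}e^{i\xi\cdot y}\mathcal G^\delta_{x,\xi}u(t)\,d\xi$$
is obtained from $h_x$ by a Fourier multiplier with values in $[0,1]$, equal to $1$ on $[-\delta,\delta]^d$. Jensen's inequality gives
$$\nu^d\int\|h^0_x\|_{p_0}^{p_0}dx\lesssim\mathsf M(t)^{2/d}S_\delta(t).$$
By Sobolev's inequality, $\|h_x-h_x^0\|_{p_0}\lesssim\delta^{2/p_0-1}\|Dh_x\|$. Both $\sup_x\|Dh_x\|^2$ and $\nu^d\int\|Dh_x\|^2dx$ are $O(\lambda^2)$. So the remainder contributes $O(\delta^{2-p_0}\lambda^{p_0})=O(1)$. Integrate over $I$ and rename $\epsilon$. ∎

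## 3. The mass in small balls

Put $T=\lambda^{-2/5}$ and $\Lambda=\lambda^{3/5}$. We use the gauge of Lemma 1.1 for this $\Lambda$, and write $P_\Lambda=\sqrt{2H_\Lambda}$. Fix a real $\phi\in C_0^\infty((\frac12,3))$ equal to $1$ on $[1,2]$.

**Lemma 3.1.** *If $\mathcal B,\mathcal B'$ are balls of radius $\ell=1/\nu$ and $\ell^2\le t\le T$, then*
$$\big\|1_{\mathcal B'}e^{-itH_\Lambda}\phi(P_\Lambda/\lambda)^21_{\mathcal B}\big\|\lesssim\ell\,t^{-1/2}\log\lambda.$$

*Proof.* We drop the index $\Lambda$ from $H,P,\Pi,B$. Let the balls have centres $0$ and $z$, and set $\rho=t^{1/2}$, $\beta=(\ell/\rho)^{1/2}$.

*Step 1: spectral clusters.* For $n\ge\lambda/4$ we claim that
$$\|1_{\mathcal B}1_{[n,n+1)}(P)\|^2\lesssim\ell.\tag{3.1}$$
Take $v$ in the range of the projection. Pass to the gauge (2.1) at the centre of the ball, and multiply by a cutoff at unit scale. On its support the potential is $O(1)$ and its divergence is $O(\Lambda)$. So the resulting function $w$ satisfies $\|(D^2-n^2)w\|\lesssim n\|v\|$.

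The Agmon–Hörmander estimate [AH] states that, uniformly in $R$,
$$\Big\|\int_{|\eta|=R}e^{iy\cdot\eta}h\,d\sigma\Big\|_{L^2(\mathcal B)}\lesssim\ell^{1/2}\|h\|_{L^2(d\sigma)}.$$
Cauchy–Schwarz in $R$ gives $\|w\|_{L^2(\mathcal B)}\lesssim\ell^{1/2}\|(1+||D|-n|)w\|\lesssim\ell^{1/2}\|v\|$, which is (3.1).

Let $\psi$ be real, even and Schwartz, with $\int\psi^2=1$ and $\operatorname{supp}\hat\psi\subset[-1,1]$. For $\lambda/2\le k\le3\lambda$ put $\psi_k(s)=\psi(\rho(s-k))+\psi(\rho(s+k))$. Given unit vectors $h,h'$ supported in $\mathcal B,\mathcal B'$, let
$$v_0=\psi_k(P)h,\qquad v'=\psi_k(P)h'.$$
By finite propagation speed for $\cos(sP)$, these smooth functions are supported within $2\rho$ of $0$ and of $z$. Sum (3.1) over $n$, and use the rapid decay of $\psi$ on the rest of the spectrum. For each fixed $j\ge0$ this gives
$$\|(P-k)^jv_0\|+\|(P-k)^jv'\|\lesssim\rho^{-j}\beta.\tag{3.2}$$

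*Step 2: the distance travelled.* Let $v(s)=e^{-isH}v_0$ for $0\le s\le t$. The usual commutator induction (cf. [RS]) gives $x^\alpha\Pi^{\alpha'}v(s)\in L^2$ for all multi-indices, which justifies what follows.

We have $[\Pi_j,\Pi_l]=iB_{jl}$ and
$$F_j:=i[H,\Pi_j]=\sum_lB_{jl}\Pi_l+J_j,\qquad|J|\lesssim\Lambda,\quad|\nabla J|\lesssim\Lambda^2.$$
By (3.2), $\|P^jv\|\lesssim\lambda^j\beta$. Commuting $H$ in $\sum_l\langle\Pi_lv,H\Pi_lv\rangle$ gives $\|\Pi_j\Pi_lv\|\lesssim\lambda^2\beta$. Hence $\|Fv\|\lesssim\lambda\beta$ and $\|PFv\|\lesssim\lambda^2\beta$.

Consider the observables
$$Y=x-s\Pi,\qquad Z=\tfrac12(x\cdot\Pi+\Pi\cdot x)-2sH,\qquad G=|x|^2-2s^2H.$$
Their Heisenberg derivatives $\partial_s+i[H,\cdot]$ are
$$\dot Y=-sF,\qquad\dot Z=F\cdot x=F\cdot Y+sF\cdot\Pi,\qquad\dot G=2Z.$$
Since $t\lambda\le\Lambda$, Duhamel's formula gives
$$\lambda\|Yv\|+\|PYv\|\lesssim\lambda(\rho+t\Lambda)\beta.$$
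By antisymmetry, $F\cdot\Pi=J\cdot\Pi-\frac i2\sum B_{jl}^2$. Therefore $\|\dot Zv\|\lesssim\lambda(\rho+t\Lambda)\beta$. The restriction $t\le T$ means exactly that $t^2\Lambda\le\rho$. Two more applications of Duhamel's formula thus give
$$\|Zv\|\lesssim\lambda\rho\beta,\qquad\|G(t)v(t)\|\lesssim t\lambda\rho\beta.\tag{3.3}$$

*Step 3: summation over the speeds.* By (3.2) and the support property of $v'$,
$$\|(G(t)-|z|^2+t^2k^2)v'\|\lesssim(|z|+t\lambda)\rho\beta.$$
Since $G(t)$ is symmetric, comparison with (3.3) and the trivial bound yield
$$|\langle v',v(t)\rangle|\lesssim\beta^2\big(1+\big||z|/\rho-\rho k\big|\big)^{-1}.$$
Finally, in operator norm,
$$\phi(P/\lambda)^2=\rho\int\phi(k/\lambda)^2\psi_k(P)^2dk+O\big((\rho\lambda)^{-1}\big).$$
The integral contributes $O(\beta^2\log\lambda)$, and the error is $O(\beta^2)$. ∎

**Proposition 3.2.** *Let $u$ be a solution of frequency $\lambda$, and let $N=\lfloor T\nu^2\rfloor$. For consecutive intervals $I_1,\dots,I_N$ of length $\nu^{-2}$,*
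$$\sum_{n=1}^N\sup_{I_n}\mathsf M\lesssim N^{1/2}\log\lambda.$$

*Proof.* We may assume that $I_1$ starts at $0$. Choose times $t_n\in I_n$ and balls $\mathcal B_n$ of radius $1/\nu$, and define
$$\mathcal Kh=\big(1_{\mathcal B_n}e^{-it_nH_\Lambda}\phi(P_\Lambda/\lambda)h\big)_{n\le N}.$$
By Lemma 3.1, the entries of the block matrix $\mathcal K\mathcal K^*$ have norms $O((1+|n-n'|)^{-1/2}\log\lambda)$. Schur's test gives $\|\mathcal K\|^2\lesssim N^{1/2}\log\lambda$.

Lemma 1.1 gives $\|(H-H_\Lambda)u\|\lesssim\lambda/\Lambda=1/T$. By Duhamel's formula and Minkowski's inequality,
$$\sum_n\|1_{\mathcal B_n}\phi(P_\Lambda/\lambda)u(t_n)\|^2\lesssim\|\mathcal K\|^2.$$
To remove the cutoff, write $\phi(P/\lambda)=\int\phi_1(s)e^{isH/\lambda^2}ds$ with $\phi_1$ Schwartz, and likewise for $P_\Lambda$. Duhamel's formula gives $\|u-\phi(P_\Lambda/\lambda)u\|\lesssim\lambda^{-2}/T$, which is negligible. ∎

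## 4. The magnetic waveguide

We look for a profile $a(y)$ such that $D_y^2+(k-a)^2$ has quasi-modes whose energy is affine in $k$. As in dispersion compensation for optical fibres, one guide is coupled to others with different group velocities. Here a narrow well is coupled by tunnelling to a chain of wide ones.

### 4.1. A finite dimensional model

For $N\in\mathbb N$ put
$$g_j=\tfrac12\sqrt{j(N+1-j)},\qquad c_j=j\sqrt{2/N},\qquad c=\sqrt{N/2}.$$
For $\mathbf t=(t_0,\dots,t_N)$, let $J(\mathbf t)$ be the symmetric tridiagonal matrix with diagonal $\mathbf t$ and off-diagonal entries $-g_1,\dots,-g_N$. Let $W=\operatorname{diag}(c_j-c)$ and
$$F(\sigma,\mathbf t):=\det\big(J(\mathbf t)-\sigma W+\tfrac12\sigma^2\big).$$

**Lemma 4.1.** *For every $n$ there are $N$ and a real affine map $\mathbb R^n\ni s\mapsto\mathbf t(s)$ such that*
$$s\mapsto\big(\partial_\sigma^iF(0,\mathbf t(s))\big)_{0\le i<n}$$
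*has a real zero at which its differential is invertible.*

*Proof.* In terms of the spin $N/2$ matrices, $J_0:=J(\frac N2,\dots,\frac N2)=\frac N2-S_x$ and $W=\sqrt{2/N}\,S_z$. The spectrum of $J_0$ is $\{0,\dots,N\}$. In its eigenbasis, $W$ is tridiagonal with zero diagonal and off-diagonal entries of modulus $\sqrt{2/N}g_j\le\sqrt{j/2}$. So $W$ is $J_0$-bounded uniformly in $N$.

Choose real $U_0,\dots,U_{n-1}\in C_0^\infty(\mathbb R)$ with
$$\pi^{-1/2}\int U_m(x)\,\partial_\sigma^ie^{-(x-\sigma)^2}\big|_{\sigma=0}\,dx=\delta_{im},\qquad0\le i,m<n.$$
Define $\mathbf t(s)$ by $J(\mathbf t(s))=J_0+\sum_ms_mU_m(W)$. By analytic perturbation theory, the lowest eigenvalue $e_N(\sigma,s)$ of $J(\mathbf t(s))-\sigma W$ extends to a simple holomorphic eigenvalue on a polydisc about $0$. The polydisc and a bound for $e_N$ on it are independent of $N$.

For $s=0$ and real $\sigma$, a rotation of the spin gives
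$$e_N(\sigma,0)=\tfrac N2\big(1-\sqrt{1+2\sigma^2/N}\big)\longrightarrow-\tfrac12\sigma^2.$$
The squared components of the ground state form a binomial law with parameter $\frac12+\sigma(2N+4\sigma^2)^{-1/2}$. By the central limit theorem,
$$\partial_{s_m}e_N(\sigma,0)\longrightarrow\pi^{-1/2}\int U_m(x)e^{-(x-\sigma)^2}dx.$$
By Vitali's theorem the $\sigma$-derivatives converge too.

Hence the maps $s\mapsto(\partial_\sigma^i(e_N+\sigma^2/2)|_{\sigma=0})_{i<n}$ have values at $0$ tending to $0$, differentials at $0$ tending to the identity, and uniformly bounded second derivatives near $0$. For large $N$ they have a nondegenerate real zero. Near it, $F$ is $e_N+\sigma^2/2$ times a nonvanishing holomorphic function. ∎

### 4.2. Ramps and junctions

Fix $0<\epsilon<1/20$, an integer $n\ge4/\epsilon$, and $N$ from Lemma 4.1. Constants may now depend on $\epsilon$. Put
$$w=\lambda^{1/5-\epsilon},\qquad Z=(\log\lambda)^{3/4},\qquad R(y)=\lambda|y|^{1+r}(1+y^2)^{-r/2}.$$
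Then $1\le yR'/R\le2$ and $|R^{(m)}|\lesssim R/|y|^m$. Also $R(z/\nu)\sim\nu^2|z|^{1+r}$ for $|z|\le\nu$.

Let $\ell=1$ if $r=1$, and $\ell=\nu^{-1}\log\lambda$ otherwise. Define wave numbers and crossing times by
$$\omega_0^2=R(\ell),\quad T_0\sim\lambda^\epsilon\nu^{-2};\qquad\omega_j^2=2\lambda wc_j,\quad T_j\sim\lambda^\epsilon(w/\lambda)^{1/2}\quad(1\le j\le N),$$
where $T_j$ is rounded so that $\omega_j^2T_j\in2\pi\mathbb N$. The choice of $w$ ensures that
$$\lambda^{-2/3}\le\tau_j:=w^2T_j\lesssim\lambda^{-3\epsilon/2},\qquad0\le j\le N.\tag{4.1}$$

Fix a smooth nondecreasing $\Theta$ with $\Theta(s)=s$ for $s\le\frac12$ and $\Theta(s)=1$ for $s\ge2$. A *ramp of type* $j$ is the function
$$Q(y)=\omega_j^2\,\Theta\big((R(y)-R(y_0))/\omega_j^2\big),\qquad0\le y\le y_1,$$
or its mirror image. Its parameters are $y_0\in[0,Z/\nu]$ and $y_1\in[y_*,y_*+2\pi/\omega_j]$, where $y_*>0$ solves $R(y_*)=3\omega_j^2$. Thus $Q=\omega_j^2$ near $[y_*,y_1]$. A *junction* consists of two ramps with the same $y_0$, joined back to back at $y=0$.

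We study the equation
$$\psi''+Q\psi=w^2V\psi,\qquad V\text{ complex},\quad|V|\lesssim1.\tag{4.2}$$
At a point where $Q=\omega_j^2$, the *data* $(\alpha,\beta)$ of $\psi$ are defined by
$$(\omega_j^{1/2}\psi,\ \omega_j^{-1/2}\psi')=w\,(\tau_j^{-1/2}\alpha,\ \tau_j^{1/2}\beta).\tag{4.3}$$

**Lemma 4.2.** *Let $\psi$ solve (4.2) on a ramp of type $j$, with data $(\alpha,\beta)$ at $y_1$. Put $\tilde Q=Q+\nu^2$ and $\mathcal E=\tilde Q^{1/2}|\psi|^2+\tilde Q^{-1/2}|\psi'|^2$. Then $\mathcal E(y)=\lambda^{o(1)}\mathcal E(y_1)$ uniformly on $[y_0,y_1]$, and*
$$\int_{y_0}^{y_1}|\psi|^2+Z\nu^{-1}|\psi(y_0)|^2\le o(1)\,(|\alpha|^2+|\beta|^2).\tag{4.4}$$
*If $j=0$, then also*
$$\int_{y_0}^{y_0+1/\nu}|\psi|^2\ge\lambda^{-\epsilon-o(1)}|\alpha|^2.\tag{4.5}$$

*Proof.* We have $y_1\sim\ell$ for $j=0$ and $y_1\sim w$ otherwise. Direct integration gives
$$Z\nu^{-2}+\int_{1/\nu}^{y_1}R^{-1/2}dy\le\lambda^{-\epsilon+o(1)}T_j.\tag{4.6}$$

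On $[y_0,2Z/\nu]$ we use $|\mathcal E'|\lesssim(Q'/\tilde Q+\nu)\mathcal E$. There $\mathcal E$ changes by a factor $e^{O(Z)}=\lambda^{o(1)}$.

On $[2Z/\nu,y_1]$ we have $Q\sim\tilde Q\sim R$. The Liouville substitution $\varphi=Q^{1/4}\psi$, $d\xi=Q^{1/2}dy$ gives $\varphi_{\xi\xi}+\varphi=e\varphi$, where
$$\int|e|\,d\xi\lesssim\int_{1/\nu}^{y_1}(y^{-2}+w^2)R^{-1/2}dy\lesssim1$$
by (4.1) and (4.6). Since $|Q'|\lesssim Q^{3/2}$ there, $\mathcal E\sim|\varphi|^2+|\varphi_\xi|^2$, and this changes by a bounded factor.

Now $\mathcal E(y_1)\sim T_j^{-1}(|\alpha|^2+\tau_j^2|\beta|^2)$, so (4.6) gives (4.4). On $[y_0,y_0+1/\nu]$ we have $\tilde Q=\lambda^{o(1)}\nu^2$. On this interval, interpolation and (4.2) give
$$\|\psi'\|\lesssim\nu\|\psi\|+\nu^{-1}\|\psi''\|\le\lambda^{o(1)}\nu\|\psi\|.$$
Hence $\int\mathcal E\le\lambda^{o(1)}\nu\int|\psi|^2$ over it, which gives (4.5). ∎

In the barrier $|y|\le y_0$ we have, in the sense of distributions,
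$$|\psi|''\ge\big(R(y_0)-R(y)-Cw^2\big)|\psi|.$$
This has two consequences.

**(B1)** Since $wy_0\to0$, the maximum of $|\psi|$ on any subinterval is at most twice its maximum at the endpoints. So (4.4) also controls the mass in the barrier.

**(B2)** If $y_0=Z/\nu$ and $\psi(0)=0$, then $|\psi'(0)|=O(\lambda^{-\infty})|\psi(y_0)|$. Indeed, the coefficient above is $\gtrsim\nu^2Z$ on $[0,y_0/2]$. Comparison with a hyperbolic sine gives growth by $\exp(C^{-1}Z^{3/2})$, and $Z^{3/2}=(\log\lambda)^{9/8}$. Then apply (B1).

**Lemma 4.3.** *For $1\le j\le N$ and large $\lambda$ there is a junction from type $j-1$ to type $j$, independent of $V$, across which the data of solutions of (4.2) are transformed by*
$$G_j+o(1),\qquad G_j:=\begin{pmatrix}0&1/g_j\\-g_j&0\end{pmatrix}.$$

*Proof.* First let $V=0$, and use the coordinates on the left of (4.3). In them $G_j$ becomes a matrix in $SL_2(\mathbb R)$ of norm $g_j^{-1}(\tau_{j-1}\tau_j)^{-1/2}$. By (4.1) this norm lies in $[\lambda^\epsilon,\lambda]$.

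The transfer matrix of the junction also lies in $SL_2(\mathbb R)$, and it is continuous in $y_0$. For $y_0=0$ its norm is $\lambda^{o(1)}$, by Lemma 4.2. For $y_0=Z/\nu$, take the solution with $\psi(-y_0)=0$ and $\psi'(-y_0)=1$. It is convex in the barrier, so on $[0,y_0]$ it dominates the solution with Cauchy data $(0,1)$ at $0$. By (B2) and Lemma 4.2, the norm then exceeds every power of $\lambda$.

Some intermediate $y_0$ therefore gives the required norm. Two matrices in $SL_2(\mathbb R)$ with equal norms differ by rotations on the left and on the right. Varying the two endpoints $y_1$ produces all such rotations. So $G_j$ is realized exactly.

For general $V$, let $\psi$ have data $z_\pm$ at the two ends. Let $\varphi$ solve the equation with $V=0$ and have a standard basis vector as its left data. The Wronskian of $\varphi$ and $\psi$ is $w^2$ times the determinant of their data, and its derivative is $w^2V\varphi\psi$. By (4.4) and (B1),
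$$|z_+-G_jz_-|\le o(1)(|z_+|+|z_-|).\qquad∎$$

### 4.3. Quasi-modes with affine energy

**Proposition 4.4.** *Let $\mu=\lambda^{1/5-2\epsilon}$. For large $\lambda$ there are a compactly supported real function $a$, a real affine function $E$, and a continuous family $\psi_k\in H^2(\mathbb R)$, $|k-\lambda|\le\mu$, supported in a common bounded interval, with the following properties.*

(i) *$|a'|_r$ is bounded independently of $\lambda$ and $\epsilon$. If $r=1$, so is every derivative of $a'$.*

(ii) *$\|(D^2+(k-a)^2-2E(k))\psi_k\|\lesssim\lambda^{-1}$, $\ \|\psi_k\|\lesssim1$ and $\|\psi_k-\psi_\lambda\|\lesssim\lambda^{-\epsilon}$.*

(iii) *On some interval $I_0$ of length $1/\nu$ we have $\|\psi_\lambda\|_{L^2(I_0)}\ge\lambda^{-\epsilon/2-o(1)}$.*

*Proof.* *The profile.* For $j=0,\dots,N$ take a plateau $Q=\omega_j^2$ of length $\omega_jT_j-t_j\tau_j/\omega_j$, with $\mathbf t$ in a bounded set. Join consecutive plateaus by the junctions of Lemma 4.3.

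Close each end of the chain by a ramp with $y_0=Z/\nu$. Choose its $y_1$ so that, for $V=0$, the solution vanishing at $y=0$ has $\beta=0$ at $y_1$. Beyond the origin of each end ramp, continue $Q$ as $\zeta(y)(R(y)-R(y_0))$. Here $\zeta\in C_0^\infty((-1,1))$ is fixed, nonnegative and equal to $1$ near $0$. Define
$$a=\lambda-\sqrt{\lambda^2-Q},\qquad2E(k)=\lambda^2+2(k-\lambda)(\lambda-cw).$$

On each ramp, $|Q'|\le C\lambda\min(|y|^r,1)$ and $|Q''|\le C\lambda|y|^{r-1}$, with $C$ independent of $\epsilon$. Also $Q'$ vanishes on the plateaus, and $Q/\lambda^2\to0$ uniformly. This bounds $|a'|_r$. If $r=1$, all derivatives of $R/\lambda$ of positive order are bounded and $\omega_j^2\ge\lambda/2$. This proves (i).

*The limit of the transfer matrices.* For $k=\lambda+w\sigma$, the equation $(D^2+(k-a)^2-2E(k))\psi=0$ is (4.2) with
$$V=\sigma^2+2\sigma(c-a/w).$$
This is bounded for bounded $\sigma$. On the $j$-th plateau it is a constant tending to $\sigma^2+2\sigma(c-c_j)$. The phase accumulated across that plateau is
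$$\omega_j^2T_j-\tau_j\big(t_j+\tfrac12V+o(1)\big).$$
Since $\omega_j^2T_j\in2\pi\mathbb N$ and $\tau_j\to0$, the data are transformed by
$$\begin{pmatrix}1&0\\d_j&1\end{pmatrix}+o(1),\qquad d_j:=t_j+\tfrac12\sigma^2-\sigma(c_j-c).$$
All the transfer matrices are holomorphic in $(\sigma,\mathbf t)$, and they converge uniformly on bounded complex sets.

On an end ramp, consider the solution of (4.2) vanishing at $y=0$. The Wronskian argument of Lemma 4.3 gives $|\beta|\le o(1)(|\alpha|+|\beta|)$ at $y_1$. We may therefore normalize the two end solutions $\psi^L,\psi^R$ to have data $(1,o(1))$.

Continue $\psi^L$ to the right end of the last plateau. Let $F_\lambda(\sigma,\mathbf t)$ be the determinant of the data of $\psi^R$ and $\psi^L$ there. In the limit, the values $\alpha_j$ on the plateaus satisfy
$$\alpha_0=1,\qquad g_{j+1}\alpha_{j+1}=d_j\alpha_j-g_j\alpha_{j-1},$$
with $g_0=0$. This is the recursion for tridiagonal determinants, so
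$$F_\lambda\longrightarrow d_N\alpha_N-g_N\alpha_{N-1}=F/(g_1\cdots g_N).$$
The convergence holds with all derivatives, and $F_\lambda$ is real for real arguments. The nondegenerate zero of Lemma 4.1 therefore persists. For large $\lambda$ we fix a real bounded $\mathbf t$ such that $|F_\lambda(\sigma,\mathbf t)|\lesssim|\sigma|^n$ for $|\sigma|\le1$.

*The quasi-modes.* Glue $\psi^L$ continuously to a multiple of $\psi^R$, and extend by zero beyond the two end zeros. By (4.3), (4.4) and (B1), the result is bounded in $L^2$. It is holomorphic in $|\sigma|<1$.

Its derivative has three jumps. The two at the ends are $O(\lambda^{-\infty})$ by (B2). The third has modulus $w^2(\omega_NT_N)^{1/2}|F_\lambda|\lesssim\lambda|\sigma|^n$. Remove each jump by subtracting a multiple of a translate of $|y|\zeta(y)$, and call the result $\psi_k$.

For $|\sigma|\le\lambda^{-\epsilon}$, that is, for $|k-\lambda|\le\mu$, the error in the equation is $O(\lambda^{3-n\epsilon})=O(\lambda^{-1})$. Cauchy's estimate gives the rest of (ii). Finally, (iii) is (4.5) on the left end ramp. ∎

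## 5. The optimal loss of derivatives

We can now state and prove the main result. Recall that $\kappa$ is given by (1.2) and $\gamma=\frac12-\frac1q$.

**Theorem 5.1.** *Let $d\ge2$ and $0\le r\le1$.*

(i) *If $|B|_r<\infty$, then (1.1) holds for every admissible pair with $p\ge q$ and every $s>\kappa\gamma$. The constant depends on the field only through a bound for $|B|_r$.*

(ii) *There is a field with $|B|_r<\infty$, independent of $x_1$, for which (1.1) fails for every admissible pair and every $s<\kappa\gamma$. If $r=1$, this field is smooth and all its derivatives are bounded.*

*Proof of (i).* Let $u$ be a solution of frequency $\lambda$, and let $N$ be as in Proposition 3.2. Since $2/d\le1$, that proposition and Hölder's inequality give
$$\sum_{n=1}^N\big(\sup_{I_n}\mathsf M\big)^{2/d}\lesssim N^{1-1/d}\log\lambda.$$
Cover $[0,1]$ by $O(\nu^2/N)$ such blocks and apply Proposition 2.3. Since $N\sim\nu^2\lambda^{-2/5}$,
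$$\int_0^1\|u(t)\|_{p_0}^{p_0}dt\lesssim_\epsilon\lambda^{2\epsilon}\nu^2N^{-1/d}\sim\lambda^{2\epsilon+2\kappa/d}.$$
As $p_0(\frac12-\frac1{p_0})=\frac2d$, this is the required bound at frequency $\lambda$ for $p=q=p_0$.

Interpolation with the conservation of mass gives $\|u\|_{L^pL^q}\lesssim_\epsilon\lambda^{\kappa\gamma+\epsilon}$ for all admissible pairs with $p\ge q$. We sum over dyadic $\lambda$. Bounded frequencies are handled by the diamagnetic and Sobolev inequalities. ∎

*Proof of (ii).* Write $x=(x_1,y,y')\in\mathbb R\times\mathbb R\times\mathbb R^{d-2}$. With the notation of Proposition 4.4, take $A=\mathsf a\,dx_1$, where
$$\mathsf a(y,y')=a(y)-\tfrac12\zeta_1(y)\zeta(|y'|)|y'|^{1+r}.$$
Here $\zeta_1\in C_0^\infty$ equals $1$ on the supports of the $\psi_k$ and has uniformly bounded derivatives. The field obeys the bounds of Proposition 4.4(i).

Let $\Omega$ be the normalized, exponentially decaying ground state of $D^2+|z|^{1+r}$ on $\mathbb R^{d-2}$, with eigenvalue $e_0$. Put
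$$\Xi_k=\psi_k(y)\,\nu^{(d-2)/2}\Omega(\nu y'),\qquad E_1(k)=E(k)+\tfrac12e_0\nu^2.$$
If $d=2$, all terms involving $y'$ and $e_0$ are omitted. Where the cutoffs equal $1$,
$$(k-\mathsf a)^2=(k-a)^2+\lambda|y'|^{1+r}+O(w|y'|^{1+r}).$$
Since $w\nu^{-1-r}\le\lambda^{-2/15}$, it follows that
$$\big\|\big(D_{y,y'}^2+(k-\mathsf a)^2-2E_1(k)\big)\Xi_k\big\|\lesssim\lambda^{-2/15}.\tag{5.1}$$

Define
$$f=\mu^{-1/2}\int e^{ikx_1}\zeta\big((k-\lambda)/\mu\big)\,\Xi_k\,dk.$$
Then $\|f\|\lesssim1$ and $\|Hf\|\lesssim\lambda^2$, so $\|(1+H)^{s/2}f\|\lesssim\lambda^s$ for $0\le s\le2$.

Let $v$ be the slope of $E_1$, and let $\chi(z)=\int e^{iz\eta}\zeta(\eta)\,d\eta$. By (5.1), Duhamel's formula, Plancherel's theorem and Proposition 4.4(ii), for $0\le t\le1$ we have
$$e^{-itH}f=e^{i\lambda x_1-itE_1(\lambda)}\,\mu^{1/2}\chi\big(\mu(x_1-vt)\big)\,\Xi_\lambda+O_{L^2}(\lambda^{-\epsilon}).$$
Consider the box
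$$|x_1-vt|\le1/\mu,\qquad y\in I_0,\qquad|y'|\le1/\nu.$$
By Proposition 4.4(iii), the main term has $L^2$ norm at least $\lambda^{-\epsilon/2-o(1)}$ on it, which dominates the error. For large $\lambda$, Hölder's inequality gives
$$\|e^{-itH}f\|_{L^q}\ge\lambda^{-\epsilon}(\mu\nu^{d-1})^\gamma\ge\lambda^{\kappa\gamma-2\epsilon},\qquad0\le t\le1.\tag{5.2}$$

Finally, take $\epsilon_m\to0$. Choose $\lambda_m\to\infty$ so fast that (5.2) holds and the constants depending on $\epsilon_m$ are at most $\lambda_m^{\epsilon_m}$. Translate the corresponding profiles in $y$ into slabs at mutual distance at least $1$, and add them. The resulting field has the stated regularity. Estimate (5.1) is local, so (5.2) remains valid for every $m$. Since $\kappa\gamma<1$ for admissible pairs, (1.1) with $s\ge0$ forces $s\ge\kappa\gamma$. The same sequence excludes $s<0$ when $q>2$, and for $q=2$ this follows from unitarity. ∎

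**Remark 5.2.** In the plane, the $L^4_{t,x}$ estimate loses $2/15$ of a derivative for bounded fields, and $9/80$ for smooth fields with bounded derivatives. In three dimensions the corresponding losses for $L^{10/3}_{t,x}$ are $13/75$ and $7/50$.
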